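\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Ising models with random couplings above six dimensions]{Critical behaviour and fluctuations of the magnetization for Ising models with random couplings above six dimensions}
\author{Claude}
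\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising ferromagnet on $\Z^d$ with independent, identically distributed non-negative couplings. An example is the bond-diluted model, the finite-dimensional counterpart of the Ising model on the Erd\H{o}s--R\'enyi graph. We assume that $d>6$ and that the degree is large. This covers spread-out models for all $d>6$ and the nearest-neighbour model in high dimension.

For every law of the couplings we prove mean-field behaviour at the point $\beta_c$ where the averaged susceptibility diverges. The averaged two-point function satisfies the triangle condition, and the susceptibility is of order $(\beta_c-\beta)^{-1}$. At $\beta_c$ the magnetization of a box of radius $R$ satisfies a quenched Central Limit Theorem. Its variance is self-averaging and lies between $R^{d+2-\eps}$ and $R^{d+2+\eps}$, up to constants. The disorder is not assumed to be weak.
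\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Description of the model}
The subject of this paper is the critical point of a finite-dimensional ferromagnet with quenched disorder. Let $\cN$ be one of the sets
\[
\{x\in\Z^d:\|x\|_1=1\}\qquad\text{or}\qquad\{x\in\Z^d:0<\|x\|_\infty\le L\},\quad L\ge2,
\]
and join $x,y\in\Z^d$ by an edge if $y-x\in\cN$. We call these the \emph{nearest-neighbour} and the \emph{spread-out} model. The edges carry independent, identically distributed couplings $J_e\in[0,\infty)$, which are not almost surely zero. We write $\P$ and $\E$ for probability and expectation with respect to the couplings.

For finite $V\subset\Z^d$ and $\beta\ge0$, the Gibbs measure with free boundary conditions gives $\sigma\in\{-1,+1\}^V$ a probability proportional to
\[
\exp\Big(\beta\sum_{e=xy\subset V}J_e\sigma_x\sigma_y\Big).
\]
By Griffiths' inequalities these measures converge as $V\uparrow\Z^d$. The limit $\la\cdot\ra_\beta$ is a random probability measure. If the $J_e$ are Bernoulli variables, we obtain the dilute Ising model. In the spread-out case its graph, restricted to any cube of side $L$, is an Erd\H{o}s--R\'enyi graph.

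The averaged two-point function, the susceptibility and the critical point are
\[
\tau_\beta(y-x)=\tau_\beta(x,y):=\E\la\sigma_x\sigma_y\ra_\beta,\qquad
\chi(\beta):=\sum_{x}\tau_\beta(x),\qquad
\beta_c:=\sup\{\beta:\chi(\beta)<\infty\}.
\]
One has $\beta_c>0$. Moreover, $\beta_c<\infty$ whenever $\P(J_e>0)$ exceeds the bond percolation threshold $p_c$ of the graph. It is convenient to measure temperature by
\[
z(\beta):=|\cN|\,\E\tanh(\beta J_e),
\]
which has a continuous, positive derivative on $(0,\infty)$. For $\Lambda_R=[-R,R]^d\cap\Z^d$ we consider the magnetization and its averaged variance,
\[
M_R:=\sum_{x\in\Lambda_R}\sigma_x,\qquad s_R^2(\beta):=\E\la M_R^2\ra_\beta .
\]

On random graphs without geometry, critical fluctuations of the magnetization have been studied in detail. In the Curie--Weiss model the limit law is Gaussian at high temperature and quartic at the critical point \cite{EN}. Bovier and Gayrard \cite{BG} introduced the version on the Erd\H{o}s--R\'enyi graph $G(N,p)$. For it, Kabluchko, L\"owe and Schubert \cite{KLS} proved a quenched Central Limit Theorem for $\beta<1$ and $pN\to\infty$. They also determined how the limit at $\beta=1$ depends on $p$. Deb and Mukherjee \cite{DM} treated general graphs of large degree, and Prodromidis and Sly \cite{PS} recently found the critical law on sparse random graphs.

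On $\Z^d$ with \emph{constant} couplings, mean-field behaviour for $d>4$ goes back to Aizenman \cite{Aiz}, Fr\"ohlich \cite{Fro}, and Aizenman and Graham \cite{AG}. The susceptibility is of order $(\beta_c-\beta)^{-1}$, and the critical fluctuations are Gaussian on an anomalous scale. The required decay of correlations comes from reflection positivity \cite{FSS}, from the lace expansion \cite{Sak}, or from the recent random walk method of Duminil-Copin, Markar, Panis and Slade \cite{DMPS}.

Much less is known on $\Z^d$ with \emph{random} couplings. The phase boundary was studied in \cite{Geo,ACCN}, and \cite{CCFS} gives a general lower bound on the correlation length exponent. In the plane, quenched convergence of interfaces for weak disorder is the subject of the recent preprint \cite{OAI}. The Harris criterion \cite{ABH} predicts that in high dimension the disorder does not change the critical exponents. We are not aware of a proof of this prediction for any exponent, in any dimension $d\ge 3$.

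The methods for constant couplings meet two obstacles. First, reflection positivity is lost. Second, diagrammatic estimates involve products of correlation functions in the same environment. These are positively correlated, so the average of a diagram is not bounded by the diagram of the averages. Rare regions of strong couplings, which also cause Griffiths singularities \cite{Gri}, make the difference hard to control.

This leaves two questions. Does the disordered model have mean-field behaviour in high dimension? And what are the fluctuations of its magnetization at the critical point, in a typical environment?

\subsection{Main results}
Our first theorem describes the critical point. We write $z_c=z(\beta_c)$, and $f^{*n}$ for the $n$-fold convolution of $f$.

\begin{theorem}\label{thm:crit}
For every $\eps\in(0,1)$ there is $n_0(\eps)$ with the following property. Let $d>6$ and $|\cN|\ge n_0(\eps)$, and let the law of the couplings be arbitrary with $\beta_c<\infty$.
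\begin{enumerate}
\item The triangle condition holds at the critical point: $\tau_{\beta_c}^{*3}(0)\le1+\eps$. Moreover, $1\le z_c\le1+\eps$.
\item For $0<\beta<\beta_c$,
\[
\frac1{z_c-z(\beta)}\le\chi(\beta)\le\frac3{z_c-z(\beta)} .
\]
In particular, $\chi(\beta)$ is of exact order $(\beta_c-\beta)^{-1}$ as $\beta\uparrow\beta_c$.
\item There are $c,C\in(0,\infty)$, depending only on $\cN$ and $\eps$, such that for all $R\ge1$
\[
c\,R^{d+2-\eps}\le s_R^2(\beta_c)\le C\,R^{d+2+\eps}.
\]
\end{enumerate}
\end{theorem}

The threshold $n_0$ does not depend on the law of the couplings. The theorem therefore applies along the whole critical curve of the dilute model. This includes strong dilution, where the expected number of edges at a vertex stays bounded.

The second theorem is the quenched limit theorem. Let $\mathcal L_R$ be the law of $M_R/s_R(\beta)$ under $\la\cdot\ra_\beta$, a random probability measure on $\R$. Let $\mathfrak N_{0,1}$ be the standard normal law and $d_K$ the Kolmogorov distance. For $f:\Lambda_R\to[-1,1]$ put $M(f)=\sum_xf(x)\sigma_x$.

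\begin{theorem}\label{thm:clt}
Assume either that $\beta=\beta_c$ and the hypotheses of Theorem~\ref{thm:crit} hold, or that $\beta<\beta_c$, with $d$ and $\cN$ arbitrary. Then, as $R\to\infty$,
\[
\E\,d_K(\mathcal L_R,\mathfrak N_{0,1})\to0
\qquad\text{and}\qquad
\frac{\la M_R^2\ra_\beta}{s_R^2(\beta)}\to1\quad\text{in }L^2(\P).
\]
More generally, for every $u\in\R$ and uniformly over $f:\Lambda_R\to[-1,1]$,
\[
\E\,\Big|\big\la e^{iuM(f)/s_R}\big\ra_\beta-\exp\Big(-\frac{u^2\,\E\la M(f)^2\ra_\beta}{2s_R^2}\Big)\Big|\to0 .
\]
\end{theorem}

For $\beta<\beta_c$ one has $s_R^2\sim\chi(\beta)|\Lambda_R|$, and the statement is in the spirit of Newman's Central Limit Theorem \cite{New}. The main case is $\beta=\beta_c$. There it says that the rescaled spin field is asymptotically Gaussian, with a covariance that does not depend on the environment. In particular, the divergence of $\chi$ is not an effect of rare environments: the critical variance is anomalous in a typical one.

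Three points are left open.
\begin{itemize}
\item We define $\beta_c$ through the susceptibility, and we do not prove that the spontaneous magnetization is positive for every $\beta>\beta_c$. Comparison with percolation gives this only for $z(\beta)>|\cN|p_c$.
\item The Harris criterion suggests that $d>4$ should suffice at positive temperature. However, our bounds are uniform up to zero temperature, where the model becomes percolation. There the triangle condition is expected to fail for $d\le6$.
\item The exponent in part (3) is obtained only up to $\eps$, which tends to $0$ as $|\cN|\to\infty$.
\end{itemize}

The proofs rest on one observation. A correlation function is a sum of weights of paths. The weight of a path \emph{decreases} in the couplings off the path, whereas correlation functions increase in them. So a path and its continuation are negatively correlated under $\P$, and they can be averaged separately in an upper bound. For lower bounds we show that two paths are nearly independent, with an error that is a sum of \emph{single} averaged two-point functions (Lemma~\ref{lem:arms}). Products of correlation functions in the same environment never have to be estimated.

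Several tools are borrowed. The paths are Aizenman's backbones \cite{Aiz}. The triangle and tree diagrams play the role they have for percolation in Aizenman and Newman \cite{AN}. The idea of iterating a finite-difference inequality over scales, guided by a lower bound on the derivative of $\chi$, is due to \cite{DMPS}. We use a short Fourier variant of it and prove everything we need.

\section{Technical preparation}\label{sec:prep}

In this section $(V,E)$ is a finite graph and $t\in[0,1)^E$, where $t_e$ stands for $\tanh(\beta J_e)$. For $\eta\subset E$ let $t^\eta=\prod_{e\in\eta}t_e$, and let $\partial\eta$ be the set of vertices of odd degree in $\eta$. We call $\eta$ even if $\partial\eta=\emptyset$. With $\sigma_A=\prod_{x\in A}\sigma_x$, the Ising model on an edge set $F\subset E$ satisfies
\[
\la\sigma_A\ra_F=\frac1{Z_F}\sum_{\eta\subset F,\ \partial\eta=A}t^\eta,
\qquad
Z_F=\sum_{\eta\subset F,\ \partial\eta=\emptyset}t^\eta .
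\]
We put $G_F(x,y)=\la\sigma_x\sigma_y\ra_F$ and omit the index if $F=E$. Removing an edge is the same as setting $t_e=0$. By Griffiths' inequalities, $\la\sigma_A\ra_F$ is non-negative and non-decreasing in $t$. Since $Z_{F\cup\{uv\}}=Z_F(1+t_{uv}G_F(u,v))$ for $uv\notin F$, adding edges one at a time shows that
\begin{equation}\label{eq:mono}
Z_F/Z_{F'}\ \text{ is non-increasing in every }t_e,\qquad F\subset F'.
\end{equation}

We next recall the expansion into paths. Fix an ordering of $E$. Given $\eta\subset E$, let a walker start at $x$. In each step it inspects, in the fixed order, the edges at its position that it has not inspected before. It stops inspecting when it finds an edge of $\eta$, and crosses that edge.

A \emph{path} is an initial piece $\omega$ of such a walk, possibly of length zero. We also write $\omega$ for the set of crossed edges, and $a\in\omega$ if the vertex $a$ is visited. Let $\bar\omega\supset\omega$ be the set of edges inspected up to the last crossing. It depends only on $\omega$, and each of its edges has an endpoint on $\omega$. The walk of $\eta$ begins with $\omega$ if and only if $\eta\cap\bar\omega=\omega$. Define
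\[
\rho(\omega):=t^\omega\,Z_{E\setminus\bar\omega}/Z .
\]
If $\partial\eta=\{x\}\triangle B$, the walker cannot get stuck at a vertex $v\notin B$, because $v$ has odd degree in the uncrossed part of $\eta$. Stopping it when it reaches $B$ gives
\begin{equation}\label{eq:expand}
\la\sigma_x\sigma_B\ra=\sum_{b\in B}\sum_\omega\rho(\omega)\,\la\sigma_{B\setminus\{b\}}\ra_{E\setminus\bar\omega}.
\end{equation}
The inner sum runs over the paths from $x$ whose only visit to $B$ is their last vertex $b$. For $B=\{y\}$ we denote these paths by $\omega:x\to y$. If $\gamma$ is a path from $x$ to $v$ that does not visit $y$ before its end, the same argument gives
\begin{equation}\label{eq:chain}
G(x,y)=\sum_{\omega:x\to y}\rho(\omega),
\qquad
\sum_{\substack{\omega:x\to y\\ \omega\text{ begins with }\gamma}}\rho(\omega)=\rho(\gamma)\,G_{E\setminus\bar\gamma}(v,y).
\end{equation}

We shall need the following classical type of correlation inequality.

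\begin{lemma}\label{lem:sets}
If $A,A'\subset V$ are disjoint and $|A|$ is even, then
\[
\la\sigma_A\sigma_{A'}\ra\le\la\sigma_A\ra\la\sigma_{A'}\ra+\sum_{a\in A,\,b\in A'}G(a,b)\,\la\sigma_{A\setminus\{a\}}\sigma_{A'\setminus\{b\}}\ra .
\]
\end{lemma}

\begin{proof}
We use induction on $|A|$, for all $t$ at once. The case $A=\emptyset$ is trivial. Pick $x\in A$ and apply \eqref{eq:expand} with $B=(A\setminus\{x\})\cup A'$. By Griffiths' inequalities and \eqref{eq:chain}, the paths that end in $A'$ contribute at most the terms with $a=x$.

For a path $\omega$ that ends at $y\in A$, apply the induction hypothesis to $A\setminus\{x,y\}$ in $E\setminus\bar\omega$. Bound the resulting factors $\la\sigma_{A'}\ra_{E\setminus\bar\omega}$ and $G_{E\setminus\bar\omega}(a,b)$ by their values in $E$. The remaining sums over $y$ and $\omega$ are parts of the expansions \eqref{eq:expand} of $\la\sigma_A\ra$ and of $\la\sigma_{A\setminus\{a\}}\sigma_{A'\setminus\{b\}}\ra$, respectively.
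\end{proof}

Let $\phi_F$ be the random-cluster measure on subsets $\xi$ of $F$, with cluster weight $2$ and edge parameters $2t_e/(1+t_e)$. Equivalently,
\[
\phi_F(\xi)=Z_F^{-1}\,t^\xi\prod_{e\in F\setminus\xi}(1-t_e)\cdot\#\{\text{even subsets of }\xi\}.
\]
We use the following standard facts \cite[Chapters 1 and 3]{Grim}. Giving independent fair signs to the clusters of $\xi$ produces the Ising model. Hence $\la\sigma_A\ra_F=\phi_F(\mathcal F_A)$, where $\mathcal F_A$ is the event that every cluster contains an even number of points of $A$. The measure $\phi_F$ satisfies the FKG inequality and is stochastically increasing in $t$ and in the boundary condition. Given the other edges, $e$ is open with probability at least $t_e$.

Let $\zeta$ contain each edge $e$ independently with probability $t_e$. On $\mathcal F_A$, the number of $\eta\subset\xi$ with $\partial\eta=A$ equals the number of even subsets of $\xi$. Off $\mathcal F_A$ it is zero. This gives the coupling of \cite{GJ,ADTW}: for every event $\cE$,
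\begin{equation}\label{eq:coupling}
\phi_F(\cE\cap\mathcal F_A)=\frac1{Z_F}\sum_{\eta\subset F,\ \partial\eta=A}t^\eta\,\mathrm{Prob}\big(\eta\cup(\zeta\cap F)\in\cE\big).
\end{equation}
In particular, let $F\subset F'$, and let $\eta_0$ be an even subset of $F$ chosen with probability $t^{\eta_0}/Z_F$. Then $\eta_0\cup(\zeta\cap F')$ has law $\phi_F$ on $F$ and is an independent Bernoulli configuration on $F'\setminus F$. By the facts just listed,
\begin{equation}\label{eq:dom}
\eta_0\cup(\zeta\cap F')\ \text{ is stochastically dominated by }\phi_{F'} .
\end{equation}

From now on the $t_e$ are independent random variables. We put
\[
\bar\rho(\omega)=\E\rho(\omega),\qquad \tau_V(x,y)=\E G(x,y),\qquad \bP=\E\phi .
\]
By \eqref{eq:mono}, $\rho(\omega)$ is non-increasing in $(t_e)_{e\notin\omega}$. Let $Y$ be a non-decreasing function of $(t_e)_{e\notin\omega}$ alone. Harris' inequality for independent variables \cite{TEH}, applied conditionally on the edges of $\omega$, gives
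\begin{equation}\label{eq:harris}
\E[\rho(\omega)Y]\le\bar\rho(\omega)\,\E Y .
\end{equation}
The same holds if $\rho(\omega)$ is multiplied by a non-negative function of further variables attached to the edges of $\omega$, independent of the other edges. Here are the first consequences.

\begin{lemma}\label{lem:upper}
Let $x,y,a,b\in V$ and let $\cE$ be an increasing event. Then
\begin{align}
\sum_{\omega:x\to y,\ a\in\omega}\bar\rho(\omega)&\le\tau_V(x,a)\tau_V(a,y),\label{eq:one}\\
\sum_{\omega:x\to y,\ a,b\in\omega}\bar\rho(\omega)&\le\tau_V(x,a)\tau_V(a,b)\tau_V(b,y)+\tau_V(x,b)\tau_V(b,a)\tau_V(a,y),\label{eq:two}\\
\bP(\{x\lr y\}\cap\cE)&\le\sum_{\omega:x\to y}\bar\rho(\omega)\,\bP(\xi\cup\omega\in\cE).\label{eq:bk}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:one}, cut $\omega$ at its first visit to $a$ and use \eqref{eq:chain}. Then apply \eqref{eq:harris} to the initial piece $\gamma$, with $Y=G_{E\setminus\bar\gamma}(a,y)$. For \eqref{eq:two}, consider the paths that reach $a$ no later than $b$. Cut them at the first visit to $b$ in the same way, and apply \eqref{eq:one} to the initial piece. The other order is symmetric.

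For \eqref{eq:bk}, use \eqref{eq:coupling} with $A=\{x\}\triangle\{y\}$. Write $\eta=\omega\cup\eta_0$ with $\omega:x\to y$ and $\eta_0\subset E\setminus\bar\omega$ even. By \eqref{eq:dom},
\[
\phi(\{x\lr y\}\cap\cE)\le\sum_{\omega:x\to y}\rho(\omega)\,\phi_{E\setminus\omega}(\xi\cup\omega\in\cE).
\]
The last factor is a non-decreasing function of $(t_e)_{e\notin\omega}$, and it is at most $\phi(\xi\cup\omega\in\cE)$. Now apply \eqref{eq:harris}.
\end{proof}

The next lemma is the key lower bound. For an edge $e=uv$ let
\[
\Pi_{uv}(x,y):=\phi_{E\setminus\{e\}}(u\lr x,\ v\lr y,\ u\nlr v).
\]

\begin{lemma}\label{lem:arms}
For every edge $e=uv$ and all $x,y\in V$,
\[
\E\Pi_{uv}(x,y)\ge\tau_V(u,x)\tau_V(v,y)-2\sum_{a,b\in V}\tau_V(u,a)\tau_V(a,x)\,\tau_V(a,b)\,\tau_V(v,b)\tau_V(b,y).
\]
\end{lemma}

\begin{proof}
Let $\omega:u\to x$ and $\omega':v\to y$ be paths without a common vertex. Neither of them crosses $e$, and $\omega\cap\bar\omega'=\omega'\cap\bar\omega=\emptyset$. Put
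\[
E'=E\setminus\{e\},\qquad E_0=E'\setminus(\omega\cup\omega'),\qquad F=E_0\setminus(\bar\omega\cup\bar\omega'),\qquad S=\sum_{a\in\omega,\,b\in\omega'}G_{E_0}(a,b).
\]

\emph{Step 1: the paths remain disconnected.}
Apply \eqref{eq:coupling} in $E'$ with $A=\{u\}\triangle\{x\}\triangle\{v\}\triangle\{y\}$. Keep only the sets $\eta=\omega\cup\omega'\cup\eta_0$ with $\eta_0\subset F$ even. No set is counted twice, since $\omega$ and $\omega'$ are recovered from the walks of $\eta$ started at $u$ and at $v$. The event defining $\Pi_{uv}(x,y)$ occurs unless $\eta_0\cup(\zeta\cap E_0)$ connects a vertex of $\omega$ to a vertex of $\omega'$. By \eqref{eq:dom} and a union bound, this has probability at most $S$. Therefore
\begin{equation}\label{eq:step1}
\Pi_{uv}(x,y)\ge\sum_{\omega,\omega'}t^\omega t^{\omega'}\frac{Z_F}{Z_{E'}}\,(1-S)_+ ,
\end{equation}
where the sum runs over the pairs without a common vertex.

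\emph{Step 2: the weights nearly factorize.}
Let $X=\prod_{ab\in\omega}(1+t_{ab}\sigma_a\sigma_b)$, and define $X'$ from $\omega'$ in the same way. Then
\[
\la X\ra_{E_0}=\frac{Z_{E_0\cup\omega}}{Z_{E_0}},\qquad
\la X'\ra_{E_0}=\frac{Z_{E_0\cup\omega'}}{Z_{E_0}},\qquad
\la XX'\ra_{E_0}=\frac{Z_{E'}}{Z_{E_0}} .
\]
The function $X$ is a non-negative combination of products $\sigma_A$ over sets $A$ of evenly many vertices of $\omega$, and similarly for $X'$. We apply Lemma~\ref{lem:sets} term by term. Adding further non-negative terms, and then using $XX'\ge0$, we get
\begin{align*}
\la XX'\ra_{E_0}&\le\la X\ra_{E_0}\la X'\ra_{E_0}+\sum_{a\in\omega,\,b\in\omega'}G_{E_0}(a,b)\la XX'\sigma_a\sigma_b\ra_{E_0}\\
&\le\la X\ra_{E_0}\la X'\ra_{E_0}+S\la XX'\ra_{E_0}.
\end{align*}
This says that $Z_{E_0\cup\omega}Z_{E_0\cup\omega'}\ge(1-S)_+Z_{E_0}Z_{E'}$. Setting $t=0$ on $\bar\omega'$ in \eqref{eq:mono} also gives $Z_F/Z_{E_0\setminus\bar\omega'}\ge Z_{E_0\setminus\bar\omega}/Z_{E_0}$. Together,
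\begin{equation}\label{eq:step2}
t^\omega t^{\omega'}\frac{Z_F}{Z_{E'}}\ge r\,r'\,(1-S)_+,
\qquad
r:=t^\omega\frac{Z_{E_0\setminus\bar\omega}}{Z_{E_0\cup\omega}},\quad
r':=t^{\omega'}\frac{Z_{E_0\setminus\bar\omega'}}{Z_{E_0\cup\omega'}} .
\end{equation}

\emph{Step 3: averaging.}
The number $r$ is the value of $\rho(\omega)$ when $t$ is set to zero on $\omega'\cup\{e\}$. So $r\ge\rho(\omega)$, and $r$ depends only on the variables on $\omega\cup E_0$. The corresponding statements hold for $r'$. Average $r$ over the variables on $\omega$, and $r'$ over those on $\omega'$. The two results and $(1-S)_+^2$ are three non-negative, non-increasing functions of $(t_f)_{f\in E_0}$. By Harris' inequality,
\[
\E\big[r\,r'(1-S)_+^2\big]\ge\E r\,\E r'\,\E(1-S)_+^2\ge\bar\rho(\omega)\bar\rho(\omega')\Big(1-2\sum_{a\in\omega,\,b\in\omega'}\tau_V(a,b)\Big)_+ .
\]
If two paths share a vertex, the last bracket is negative, because $\tau_V(a,a)=1$. So \eqref{eq:step1} and \eqref{eq:step2} give
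\[
\E\Pi_{uv}(x,y)\ge\sum_{\omega:u\to x}\ \sum_{\omega':v\to y}\bar\rho(\omega)\bar\rho(\omega')\Big(1-2\sum_{a\in\omega,\,b\in\omega'}\tau_V(a,b)\Big),
\]
now with the sum over all pairs. The claim follows from \eqref{eq:chain} and \eqref{eq:one}.
\end{proof}

Finally, we record how $G(x,y)$ depends on a single edge $e=uv$. Let $g_0$, $g_1$ and $g$ be the expectations of $\sigma_x\sigma_y$, $\sigma_x\sigma_y\sigma_u\sigma_v$ and $\sigma_u\sigma_v$ in $E\setminus\{e\}$. Then
\[
G(x,y)=\frac{g_0+t_eg_1}{1+t_eg}.
\]
Put $\pi_e=\Pi_{uv}(x,y)+\Pi_{vu}(x,y)$. Then $g_1=\phi_{E\setminus\{e\}}(x\lr y,\,u\lr v)+\pi_e$. The event that $x$ and $y$ are connected in $\xi\cup\{e\}$ is increasing and has probability $g_0+\pi_e$. Its intersection with $\{u\lr v\}$ is $\{x\lr y,\,u\lr v\}$. So the FKG inequality gives $g_1-g_0g\ge(1+g)\pi_e$. It follows that $G(x,y)$ is concave in $t_e$, and that
\begin{equation}\label{eq:edge}
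G(x,y)-g_0=t_e\,\frac{g_1-g_0g}{1+t_eg}\ge t_e\pi_e,
\qquad
\frac{\partial G(x,y)}{\partial t_e}=\frac{g_1-g_0g}{(1+t_eg)^2}\ge\frac{\pi_e}2 .
\end{equation}

\section{Proof of Theorem \ref{thm:crit}}

In this section an \emph{environment} is any i.i.d.\ family $(t_e)$ with values in $[0,1)$, indexed by the edges of our graph on $\Z^d$. It determines $z=|\cN|\,\E t_e$, the function $\tau$, which is the increasing limit of the $\tau_V$, and $\chi=\sum_x\tau(x)$. The function $\tau$ is invariant under permutations and sign changes of the coordinates. We put
\[
D:=\mathbf 1_{\cN}/|\cN|,\qquad T:=(D*\tau^{*3})(0).
\]
We begin with an upper and a lower bound on the growth of $\chi$.

\begin{lemma}\label{lem:diff}
Let $(t_e',t_e)$ be i.i.d.\ pairs with $t_e'\le t_e$, and let primes refer to the environment $t'$. Then
\begin{equation}\label{eq:diff}
\tau\le\tau'+(z-z')\,\tau'*D*\tau .
\end{equation}
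If $\lambda:=(z-z')\chi'<1$, then, with $P=\tau'*D/\chi'$,
\begin{equation}\label{eq:iter}
\tau\le\sum_{l\ge0}\lambda^l\,P^{*l}*\tau',\qquad\text{and in particular }\chi<\infty .
\end{equation}
Whenever $\chi<\infty$, one has $0\le1/\chi'-1/\chi\le z-z'$.
\end{lemma}

\begin{proof}
We work in a finite $V$ and first assume that $t_e'\in\{0,t_e\}$. Call $e$ \emph{new} if $t_e'<t_e$. Expand $G(x,y)$ by \eqref{eq:chain}. A path without new edges satisfies $\rho(\omega)\le\rho'(\omega)$ by \eqref{eq:mono}. So these paths contribute at most $G'(x,y)$.

Cut every other path after its first new edge $e$, crossed from $u$ to $v$. Let $\gamma$ be the initial piece, and let $I_\gamma$ be the indicator that $e$ is the only new edge of $\gamma$. By \eqref{eq:chain} and \eqref{eq:harris}, the averaged contribution of $\gamma$ is at most $\E[I_\gamma\rho(\gamma)]\,\tau_V(v,y)$. If $I_\gamma=1$, then $t_e'=0$, so \eqref{eq:mono} gives
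\[
I_\gamma\,\rho(\gamma)\le(t_e-t_e')\,(t')^{\gamma\setminus\{e\}}\,Z'_{E\setminus\bar\gamma}\big/Z'_{E\setminus\{e\}} .
\]
Fix $(u,v)$. The sets $\eta=(\gamma\setminus\{e\})\cup\eta_0$, with $\eta_0\subset E\setminus\bar\gamma$ even, avoid $e$ and satisfy $\partial\eta=\{x\}\triangle\{u\}$. They are distinct, because $\gamma$ is the walk of $\eta\cup\{e\}$ up to the crossing of $e$. Hence
\[
\sum_\gamma I_\gamma\,\rho(\gamma)\le(t_e-t_e')\,G'_{E\setminus\{e\}}(x,u).
\]
The two factors on the right are independent, so the mean is at most $(z-z')|\cN|^{-1}\tau_V'(x,u)$. Summing over $(u,v)$ and letting $V\uparrow\Z^d$ gives \eqref{eq:diff}.

In the general case let $t_e''$ equal $t_e$ with conditional probability $t_e'/t_e$, and $0$ otherwise. Then $z''=z'$. Since $G$ is concave in each variable, Jensen's inequality applied edge by edge gives $\tau''\le\tau'$. So \eqref{eq:diff} for $(t'',t)$ implies \eqref{eq:diff} for $(t',t)$.

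Iterating \eqref{eq:diff} and using $\tau\le1$ gives \eqref{eq:iter}. Summing \eqref{eq:diff} over $\Z^d$ gives the last claim.
\end{proof}

We consider two increasing families of environments, both parametrized by $z$. The \emph{temperature family} is $t_e=\tanh(\beta J_e)$, $\beta>0$. The \emph{dilution family} of a given environment keeps each $t_e$ independently with some probability $p\in[0,1]$, and sets it to zero otherwise.

\begin{lemma}\label{lem:lower}
Let $\kappa=1$ for a dilution family and $\kappa=\frac12$ for the temperature family. If $z_1<z_2$ and $\chi(z_2)<\infty$, then
\[
\frac1{\chi(z_1)}-\frac1{\chi(z_2)}\ge\kappa\,\big(1-2T(z_2)\big)(z_2-z_1).
\]
\end{lemma}

\begin{proof}
In a finite $V$, the quantity $\pi_e$ does not depend on $t_e$. For a dilution family we use the first inequality in \eqref{eq:edge} and Russo's formula. For the temperature family we use the second inequality and the chain rule, noting that $\partial_\beta t_e\le1/\beta$. In both cases
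\[
\frac{d}{dz}\tau_V(0,y)\ge\kappa\sum_{u,v\in V}D(v-u)\,\E\Pi_{uv}(0,y).
\]
All terms are non-negative, so we may restrict $(u,v)$ to a fixed finite set. Insert Lemma~\ref{lem:arms}, integrate over $z$, and let $V\uparrow\Z^d$. Then remove the restriction and sum over $y$. All sums converge absolutely, because $\chi(z_2)<\infty$. The main term sums to $\chi^2$ and the error term to $2\chi^2T$. Thus
\[
\chi(z_2')-\chi(z_1')\ge\kappa\big(1-2T(z_2)\big)\int_{z_1'}^{z_2'}\chi(z)^2\,dz,\qquad z_1\le z_1'<z_2'\le z_2 .
\]
By Lemma~\ref{lem:diff}, $\chi$ is Lipschitz on $[z_1,z_2]$. So $-(1/\chi)'\ge\kappa(1-2T(z_2))$ almost everywhere, and the claim follows.
\end{proof}

We now show that these two lemmas force $T$ to be small. Fix an integer $m\ge1024$ and put
\[
K=8m^2,\qquad\delta=\frac1{16K},\qquad\alpha=|\cN|^{-1/3}.
\]
We assume that $d\ge7$ and $|\cN|\ge84$. Fourier transforms are functions on $(\R/2\pi\Z)^d$, and integrals and volumes there refer to the normalized Lebesgue measure.

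Consider an environment with $1<\chi<\infty$ and $T\le\delta$. Let $n$ be the integer with $K^{n-1}<\chi\le K^n$. Along the dilution family, $\chi$ is continuous. So we can choose $0=z_0<\dots<z_n=z$ such that the corresponding functions $\tau_j$ have total mass $\chi_j=K^j$ for $j<n$. Here $\tau_0=\mathbf 1_{\{0\}}$ and $\tau_n=\tau$. For $j<n$ define
\[
\lambda_j=(z_{j+1}-z_j)\chi_j,\qquad P_j=\frac{\tau_j*D}{\chi_j},\qquad W_j=\sum_{l\ge0}\lambda_j^l\,P_j^{*l}*\tau_j .
\]
Lemma~\ref{lem:lower} gives $(1-2\delta)\lambda_j\le1-1/K$. Together with \eqref{eq:iter}, this yields
\begin{equation}\label{eq:scales}
1-\lambda_j\ge\frac1K-2\delta=\frac7{8K},\qquad \tau_j\le\tau_{j+1}\le W_j,\qquad \hat W_j=\frac{\hat\tau_j}{1-\lambda_j\hat P_j}.
\end{equation}
Each $P_j$ is a symmetric probability distribution. The next lemma says that it spreads over a distance of at least $m^j$.

\begin{lemma}\label{lem:spread}
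Let $A_j=\{k:\hat P_j(k)>\frac12\}$. For $j<n$,
\[
\vol(A_j)\le\alpha\,m^{-7j}\qquad\text{and}\qquad\vol(A_j)\le C_d\,m^{-dj},
\]
where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $j+1<n$. By \eqref{eq:scales}, $W_j$ has total mass at most $\frac87\chi_{j+1}$, and so $\|W_j-\tau_{j+1}\|_1\le\frac17\chi_{j+1}$. Consequently
\[
\hat P_{j+1}\le\frac{\hat P_j}{K(1-\lambda_j\hat P_j)}+\frac17 .
\]
If $\hat P_j(k)\le1-4/K$, the first term is at most $\frac14$. Hence $1-\hat P_j<4/K=1/(2m^2)$ on $A_{j+1}$.

The function $k\mapsto(1-\hat P_j(k))^{1/2}$ is subadditive, since it equals $2^{-1/2}$ times the $L^2(P_j)$-norm of $x\mapsto1-e^{ik\cdot x}$. So every sum of $m$ elements of $A_{j+1}$ lies in $A_j$. All these sets contain $0$, and $P_0=D$. With $M=m^j$ we conclude by induction that
\begin{equation}\label{eq:sumset}
\hat D(k)>\tfrac12\quad\text{whenever $k$ is a sum of at most $M$ elements of }A_j .
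\end{equation}
We combine this with an elementary fact. If $a\le\pi/2$ and the numbers $\theta,2\theta,\dots,M\theta$ all lie in $(-a,a)$ modulo $2\pi$, then $\theta\in(-a/M,a/M)$ modulo $2\pi$.

In the spread-out model,
\[
\frac{|\cN|\hat D(k)+1}{|\cN|+1}=\prod_{i=1}^d\frac{\sin((2L+1)k_i/2)}{(2L+1)\sin(k_i/2)} .
\]
For $|k_i|\le\pi$, the $i$-th factor has modulus at most $\min\{1,\pi/((2L+1)|k_i|)\}$. So $\hat D(k)>\frac12$ forces $|k_i|<\pi/L$ for all $i$. Applying \eqref{eq:sumset} to the multiples of $k\in A_j$ gives $\vol(A_j)\le(LM)^{-d}$. Both claims follow, because $|\cN|\le L^{3d}$ and $d\ge7$.

In the nearest-neighbour model, $\hat D(k)=d^{-1}\sum_i\cos k_i$ and $d\ge42$. Let $\psi(\theta)=M^{-1}\sum_{l=1}^M\cos(l\theta)$. By \eqref{eq:sumset}, $\sum_i\psi(k_i)>d/2$ on $A_j$. For uniform $k$, the variables $\psi(k_i)$ are independent, centred and bounded by $1$, with variance $1/(2M)$. So their Laplace transform at $s>0$ is at most $\exp((e^s-1-s)/(2M))$. Markov's inequality with $s=\log(1+M)$ gives
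\[
\vol(A_j)\le\exp\Big(-\frac d2\Big[\Big(1+\frac1M\Big)\log(1+M)-1\Big]\Big)\le(eM)^{-d/6}\le\alpha M^{-7}.
\]
The middle step holds for $M=1$ and for $M\ge8$, which are the only cases that occur.

For the second claim we may assume that $M':=\lfloor M/(2d)\rfloor\ge1$. The set $A_j$ is invariant under permutations and sign changes of the coordinates. So for $k\in A_j$ and each $i$, the vector $2k_i(1,\dots,1)$ is a sum of $2d$ elements of $A_j$. By \eqref{eq:sumset}, $\cos(2lk_i)>\frac12$ for $l\le M'$. The elementary fact above now gives $\vol(A_j)\le(3M')^{-d}$.
\end{proof}

\begin{proposition}\label{prop:triangle}
There is $n_0$, depending only on $m$, such that the following holds for $d\ge7$ and $|\cN|\ge n_0$. Every environment with $\chi<\infty$ satisfies
\[
T\le\delta/2,\qquad\tau^{*3}(0)\le1+\delta/2,\qquad\|\hat\tau\|_3\le2 .
\]
\end{proposition}

\begin{proof}
We first prove the three bounds under the additional assumption $T\le\delta$. They are trivial if $\chi=1$, so we may use the construction above. Constants $C$ depend only on $m$.

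Let $Q_j=\|D*\tau_j*\tau_j\|_2^2=\int\hat D^2\hat\tau_j^4$. Then $Q_0=1/|\cN|\le\alpha$. The factor $(1-\lambda_j\hat P_j)^{-1}$ is at most $2$ off $A_j$, and at most $2K$ on $A_j$. Since $0\le\tau_{j+1}\le W_j$, Lemma~\ref{lem:spread} gives
\[
Q_{j+1}\le\int\hat D^2\,\hat W_j^4\le16\,Q_j+(2K)^4K^{4j}\vol(A_j)\le16\,Q_j+C\alpha\,(8^4m)^j .
\]
Hence $Q_j\le C\alpha(8^4m)^j$.

The increments $\Delta_j=\tau_{j+1}-\tau_j$ satisfy
\begin{equation}\label{eq:incr}
0\le\Delta_j\le\sum_{l\ge1}\lambda_j^l\,P_j^{*l}*\tau_j .
\end{equation}
So $\|\Delta_j\|_2\le2K\|P_j*\tau_j\|_2=2K^{1-j}Q_j^{1/2}$. Also $\|\Delta_j\|_1\le K^{j+1}$. Therefore
\[
\int|\hat\Delta_j|^3\le\|\Delta_j\|_1\|\Delta_j\|_2^2\le4K^{3-j}Q_j\le C\alpha\,(512/m)^j\le C\alpha\,2^{-j}.
\]
Summing the $L^3$-norms over $j$ gives $\|\hat\tau-1\|_3\le C\alpha^{1/3}$. If $n_0$ is large, it follows that $\|\hat\tau\|_3\le2$ and $\int|\hat\tau^3-1|\le\delta/2$. Since $\tau^{*3}(0)=\int\hat\tau^3$ and $T=\int\hat D(\hat\tau^3-1)$, all three bounds hold.

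It remains to remove the assumption. Along the dilution family of the given environment, $\|\tau_z-\tau_{z'}\|_1=|\chi(z)-\chi(z')|$. So $T$ is a continuous function of $z$. It vanishes at $z=0$, and we have just shown that it takes no value in $(\delta/2,\delta]$. Hence $T\le\delta/2$ on the whole family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Choose $m\ge\max\{1024,8^{1/\eps}\}$, so that $2\delta\le\eps$. Take $n_0$ from Proposition~\ref{prop:triangle}. The proposition applies to every $\beta<\beta_c$. Since $\tau_\beta(x)$ is a supremum of continuous increasing functions of $\beta$, we have $\tau_\beta\uparrow\tau_{\beta_c}$ as $\beta\uparrow\beta_c$.

\emph{Parts (1) and (2).} The bound on $\tau_{\beta_c}^{*3}(0)$ follows by monotone convergence. Let $0\le\beta<\beta_c$. If $(z_c-z(\beta))\chi(\beta)<1$, then \eqref{eq:iter} would make $\chi$ finite beyond $\beta_c$. This proves the lower bound in (2), and for $\beta=0$ it gives $z_c\ge1$.

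For $0<\beta<\beta'<\beta_c$, Lemma~\ref{lem:lower} for the temperature family gives
\[
1/\chi(\beta)\ge\tfrac12(1-\delta)\big(z(\beta')-z(\beta)\big).
\]
Letting $\beta'\uparrow\beta_c$ proves the upper bound in (2). The same lemma for the dilution family, with $z_1=0$, gives $(1-\delta)z(\beta)\le1$ for $\beta<\beta_c$. So $z_c\le1+\eps$.

\emph{Part (3), lower bound.} From here on, constants depend on $\cN$ and $m$. We write $\Lambda=\Lambda_R$ and use the scales $\tau_j$ of the environment at some $\beta<\beta_c$. By (2), their number $n$ tends to infinity as $\beta\uparrow\beta_c$.

Let $v_D=\sum_x|x|^2D(x)$ and $v_j=\chi_j^{-1}\sum_x|x|^2\tau_j(x)$. Variances add under convolution. So for $j+1<n$, \eqref{eq:scales} gives
\[
v_{j+1}\le\frac1K\sum_{l\ge0}\lambda_j^l\,(l+1)(v_j+v_D)\le4K(v_j+v_D).
\]
Hence $v_j\le2v_D(4K)^j$. For large $R$, let $j$ be maximal with $4v_D(4K)^j\le R^2$, and take $\beta$ so close to $\beta_c$ that $n>j$. By Markov's inequality,
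\[
\sum_{x\in\Lambda}\tau_{\beta_c}(x)\ge\sum_{x\in\Lambda}\tau_j(x)\ge\tfrac12K^j\ge c\,R^{2\log K/\log(4K)}\ge c\,R^{2-\eps}.
\]
The lower bound follows, because $s_R^2=\sum_x\tau(x)\,(\mathbf 1_\Lambda*\mathbf 1_\Lambda)(x)$ and
\begin{equation}\label{eq:box}
\mathbf 1_\Lambda*\mathbf 1_\Lambda\ge2^{-d}|\Lambda|\,\mathbf 1_\Lambda .
\end{equation}

\emph{Part (3), upper bound.} Let $i$ be minimal with $m^i\ge R$, and take $\beta$ so close to $\beta_c$ that $n>i$. Put $Y_j=\|\tau_j*\mathbf 1_\Lambda\|_2^2$, so that $Y_i\le K^{2i}|\Lambda|$. We argue as for $Q_j$, now with the second bound of Lemma~\ref{lem:spread}. Since $K^2\le m^d$, we get for $i\le j<n$
\[
Y_{j+1}\le4Y_j+4K^{2j+2}|\Lambda|^2\vol(A_j)\le4Y_j+CK^{2i}|\Lambda| .
\]
Hence $Y_j\le C4^{j-i}K^{2i}|\Lambda|$. By \eqref{eq:incr},
\[
\sum_{x,y\in\Lambda}\Delta_j(x-y)\le2K\int|\hat P_j\hat\tau_j|\,|\hat{\mathbf 1}_\Lambda|^2\le2K^{1-j}Y_j .
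\]
Writing $\tau_\beta=\tau_i+\sum_{i\le j<n}\Delta_j$, we obtain
\[
s_R^2(\beta)\le K^i|\Lambda|+CK^i|\Lambda|\sum_{j\ge i}(4/K)^{j-i}\le C\,R^{d+\log K/\log m}\le C\,R^{d+2+\eps}.
\]
The constant does not depend on $\beta$, so we may let $\beta\uparrow\beta_c$.
\end{proof}

\section{Proof of Theorem \ref{thm:clt}}

The magnetization is a sum of independent signs, weighted by cluster sizes. We show that no cluster has a noticeable weight and that the sum of the squared weights is concentrated. Both facts follow from a tree bound for the averaged measure $\bP$. We fix $\beta$, write $\tau=\tau_\beta$, and work in a finite set $V\supset\Lambda=\Lambda_R$. Define
\[
\Theta(x_1,x_2,x_3,x_4)=\sum_{\{i,j\},\{k,l\}}\ \sum_{a,b\in\Z^d}\tau(x_i,a)\tau(x_j,a)\,\tau(a,b)\,\tau(b,x_k)\tau(b,x_l),
\]
where the first sum runs over the three ways to split $\{1,2,3,4\}$ into two pairs.

\begin{lemma}\label{lem:tree}
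The $\bP$-probability that $x_1,\dots,x_4$ lie in one cluster is at most $\Theta(x_1,\dots,x_4)$. Moreover,
\[
0\le\bP(x_1\lr x_2,\ x_3\lr x_4)-\tau_V(x_1,x_2)\tau_V(x_3,x_4)\le\Theta(x_1,\dots,x_4).
\]
\end{lemma}

\begin{proof}
The lower bound follows from the FKG inequality for $\phi$ and Harris' inequality for the couplings.

Write $x\lr\omega$ if $x$ is connected in $\xi$ to a vertex of $\omega$. If $x_3$ and $x_4$ are connected in $\xi\cup\omega$, then either they are connected in $\xi$, or $x_3\lr\omega$ and $x_4\lr\omega$. If both are connected to $x_1\in\omega$ in $\xi\cup\omega$, the second alternative holds. So by \eqref{eq:bk}, both quantities in the lemma are at most
\[
\sum_{\omega:x_1\to x_2}\bar\rho(\omega)\,\bP(x_3\lr\omega,\ x_4\lr\omega).
\]
A union bound over the vertex $a\in\omega$ reached by $x_3$, and a second application of \eqref{eq:bk}, bound this by
\[
\sum_{\omega:x_1\to x_2}\bar\rho(\omega)\sum_{a\in\omega}\ \sum_{\omega':x_3\to a}\bar\rho(\omega')\sum_{b\in\omega\text{ or }b\in\omega'}\tau(b,x_4).
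\]
By \eqref{eq:one}, the terms with $b\in\omega'$ give the splitting $\{1,2\},\{3,4\}$. By \eqref{eq:two}, the terms with $b\in\omega$ give the other two.
\end{proof}

\begin{proposition}\label{prop:clt}
Let
\[
\theta_R:=3\cdot4^d\,|\Lambda|^{-2}\sum_{x,y\in\Lambda}\tau^{*3}(x-y).
\]
For every $f:\Lambda\to[-1,1]$ and $u\in\R$, we have $\Var\big(\la M(f)^2\ra_\beta\big)\le\theta_Rs_R^4$ and
\[
\E\,\Big|\big\la e^{iuM(f)/s_R}\big\ra_\beta-\exp\Big(-\frac{u^2\,\E\la M(f)^2\ra_\beta}{2s_R^2}\Big)\Big|\le\frac{u^4}8\,\theta_R+\frac{u^2}2\sqrt{\theta_R}.
\]
\end{proposition}

\begin{proof}
Let $h=\tau*\mathbf 1_\Lambda$. By \eqref{eq:box}, the Cauchy--Schwarz inequality and translation invariance,
\[
h(a)\le\frac{2^d}{|\Lambda|}\,\E\Big\la M_R\sum_{x\in\Lambda+a}\sigma_x\Big\ra_\beta\le\frac{2^ds_R^2}{|\Lambda|},\qquad a\in\Z^d .
\]
Therefore
\[
\sum_{x_1,\dots,x_4\in\Lambda}\Theta=3\sum_{a,b}h(a)^2\tau(a,b)h(b)^2\le3\|h\|_\infty^2\sum_{x,y\in\Lambda}\tau^{*3}(x-y)\le\theta_Rs_R^4 .
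\]
For a cluster $\mathcal C$ of $\xi$ let $w_{\mathcal C}=\sum_{x\in\mathcal C\cap\Lambda}f(x)$, and put $X_2=\sum_{\mathcal C}w_{\mathcal C}^2$ and $X_4=\sum_{\mathcal C}w_{\mathcal C}^4$. Expand both sums over vertices. Lemma~\ref{lem:tree} then shows that the variance of $X_2$ and the mean of $X_4$ under $\bP$ are at most $\theta_Rs_R^4$.

In the volume $V$,
\[
\la M(f)^2\ra=\phi(X_2),\qquad \big\la e^{iuM(f)/s_R}\big\ra=\phi\Big(\prod_{\mathcal C}\cos(uw_{\mathcal C}/s_R)\Big).
\]
The first identity gives the variance bound. Since $|\cos x-e^{-x^2/2}|\le x^4/8$, the product differs from $\exp(-u^2X_2/(2s_R^2))$ by at most $u^4X_4/(8s_R^4)$. Replacing $X_2$ by its mean $\E\la M(f)^2\ra$ costs at most $u^2\sqrt{\theta_R}/2$ in expectation. This proves both bounds in $V$. They pass to the limit $V\uparrow\Z^d$ by bounded convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
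We first show that $\tau^{*3}$ is finite and tends to $0$ at infinity, which implies $\theta_R\to0$. For $\beta<\beta_c$ this is clear, because $\tau^{*3}$ is summable.

Let $\beta=\beta_c$. Since $\sum_x\tau(x)^2\le\tau^{*3}(0)<\infty$, the functions $\hat\tau_{\beta'}$ converge to $\hat\tau$ in $L^2$ as $\beta'\uparrow\beta_c$. By Proposition~\ref{prop:triangle} and Fatou's lemma, $\hat\tau\in L^3$. The functions $\tau(x)\prod_i(1-|x_i|/l)_+$ increase to $\tau$ as $l\to\infty$. Their Fourier transforms are the Fej\'er means of $\hat\tau$, and these converge to $\hat\tau$ in $L^3$. Hence
\[
\tau^{*3}(x)=\int\hat\tau(k)^3e^{-ik\cdot x}\,dk ,
\]
which tends to $0$ by the Riemann--Lebesgue lemma.

Proposition~\ref{prop:clt} now gives the statement about general $f$. With $f\equiv1$ it also gives $\la M_R^2\ra_\beta/s_R^2\to1$ in $L^2(\P)$. Finally, we apply Esseen's smoothing inequality \cite[Section XVI.3]{Fel} for fixed couplings and take expectations. For every $U>0$,
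\[
\E\,d_K(\mathcal L_R,\mathfrak N_{0,1})\le\frac1\pi\int_{-U}^U\Big(\frac{|u|^3}8\,\theta_R+\frac{|u|}2\sqrt{\theta_R}\Big)du+\frac{24}{\pi\sqrt{2\pi}\,U}.
\]
Letting first $R\to\infty$ and then $U\to\infty$ completes the proof.
\end{proof}

\end{document}
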